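\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\Om}{\mathcal{O}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\td}{td}

\begin{document}

\title[Virtual polytopes and rigidity of toric Fano manifolds]{Ehrhart polynomials of virtual polytopes and rigidity of toric Fano manifolds}
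\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57S12, 14M25, 14J45, 53D20, 52B20}
\keywords{Toric Fano manifold, virtual polytope, Ehrhart polynomial, cohomological rigidity, monotone symplectic manifold}

\begin{abstract}
In this paper we show that a monotone lattice polytope is determined by the Ehrhart polynomial on its group of virtual polytopes. We deduce that two toric Fano manifolds, of any dimension, are isomorphic as varieties if and only if there is a homeomorphism between them which preserves the first Chern class. In particular, a monotone symplectic manifold carries at most one toric structure. This answers a question of McDuff.
\end{abstract}

\maketitle

\section{Introduction}

Pukhlikov and Khovanskii~\cite{PK1,PK2} extended the volume and the number of lattice points from convex polytopes to virtual ones, where both become polynomial functions. The volume polynomial determines the cohomology ring of a smooth projective toric variety. Khovanskii, Limonchenko and Monin~\cite{KLM} obtained such a description for all generalized quasitoric manifolds. It is natural to ask the converse: how much of the manifold, and of the torus action on it, can be read off from these polynomials?

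In toric topology this is the subject of the rigidity problems of Masuda and Suh~\cite{MS}. A toric manifold is determined by its equivariant cohomology together with the equivariant first Chern class, see~\cite{Ma,HKM}. Without the action much is lost. The Hirzebruch surfaces $F_0$ and $F_2$ are diffeomorphic by a map preserving Chern classes. Moreover, Fu, Gong, Ivanov and Li~\cite{FGIL} recently showed that the cohomology ring of a toric manifold does not determine its homotopy type.

Toric Fano manifolds are expected to be much more rigid. McDuff~\cite{McD} proved, with an argument of Borisov, that only finitely many symplectic toric manifolds have a given cohomology ring and given classes $[\omega]$, $c_1$, $c_2$. She asked whether a \emph{monotone} symplectic manifold can have more than one toric structure. Cho, Lee, Masuda and Park~\cite{CLMP1} conjectured that it cannot. They also made the stronger conjecture that a toric Fano manifold is determined by its cohomology ring and $c_1$. Positive results were obtained for second Betti number two~\cite{McD,Fa,CLMP2}, for Bott manifolds~\cite{CLMP1}, and, using classifications, in complex dimension at most four or for very large Picard number~\cite{HKM}. The smooth classification of toric Fano fourfolds was completed in~\cite{Ch}. We are not aware of an earlier result of this kind which covers all toric Fano manifolds.

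Our aim is to prove the following theorem. Here the \emph{Ehrhart polynomial} of a toric manifold $X$ is the function $L\mapsto\chi(X,L)$ on the group $\Pic X=H^2(X;\Z)$ of virtual lattice polytopes modulo translations.

\begin{theorem}\label{thm:main}
Let $X$ and $X'$ be toric Fano manifolds and let $\varphi\colon H^2(X;\Z)\to H^2(X';\Z)$ be a group isomorphism. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $\varphi$ is induced by an isomorphism of toric varieties;
\item[(ii)] $\varphi$ is induced by a homeomorphism and preserves the first Chern class;
\item[(iii)] $\varphi$ extends to an isomorphism of integral cohomology rings which preserves the first Chern class and the Pontryagin classes;
\item[(iv)] $\varphi$ preserves the Ehrhart polynomial.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:mcduff}
Any two toric actions on a closed connected monotone symplectic manifold are conjugate by a symplectomorphism, up to an automorphism of the torus.
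\end{corollary}

Thus McDuff's question is settled in all dimensions, and the rigidity behind it is already topological. Neither the Fano condition nor the condition on $c_1$ can be dropped (Remark~\ref{rem:sharp}). We do not prove the stronger conjecture of~\cite{CLMP1}. Theorem~\ref{thm:main} reduces it to the invariance of Pontryagin classes (Remark~\ref{rem:open}).

\medskip
{\bf Short virtual polytopes.} In the first part of the paper we work with a single toric Fano manifold $X$, with invariant prime divisors $D_1,\dots,D_m$. Section~2 fixes the notation and recalls two properties of monotone polytopes.

In Section~3 we study the quadratic form $q=\sum D_i^2$ on $H_2(X;\R)$. The class $p_1(X)$ gives $q$ only modulo the quadratic Stanley--Reisner relations. We show that in the Fano case $q$ has a minimality property which removes this ambiguity. The identities $c_1=\sum D_i$ and $p_1=\sum D_i^2$ are also the starting point of the finiteness theorem in~\cite{McD}, where they are combined with the Hodge index theorem.

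In Section~4 we call a virtual polytope \emph{short} if it lies in the open unit ball of the norm dual to $q$. All the $D_i$ are short. We prove that short virtual polytopes have no higher cohomology. On them, therefore, the Ehrhart polynomial counts decompositions into sums of the $D_i$.

\medskip
{\bf Rigidity of toric Fano manifolds.} In the second part we compare two manifolds. In Section~5 we show that an isomorphism of Ehrhart polynomials preserves $q$, and hence shortness. The classes $D_i$ can then be recovered one after another, in order of increasing degree. In Section~6 we derive Theorem~\ref{thm:main} and its symplectic consequences.

\section{Virtual polytopes and toric Fano manifolds}

In this section we collect the known facts which will be used. The standard results on toric varieties can be found in~\cite{CLS}.

\subsection{The volume polynomial and the Ehrhart polynomial}
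Let $M$ and $N$ be dual lattices of rank $n\ge1$. Let $\Sigma$ be the fan of a smooth projective toric variety $X$, and let $v_1,\dots,v_m\in N$ be the primitive generators of its rays. A virtual lattice polytope with fan $\Sigma$ is given by its support numbers $a\in\Z^m$. When it is convex, it is the polytope
\[
P(a)=\{u\in M_\R : \langle u,v_i\rangle\ge -a_i \text{ for all } i\}.
\]
Virtual lattice polytopes modulo translations form the free abelian group $\Pm_\Sigma$ defined by the exact sequence
\begin{equation}\label{eq:seq}
0\to M\to\Z^m\to\Pm_\Sigma\to0,\qquad u\mapsto(\langle u,v_1\rangle,\dots,\langle u,v_m\rangle).
\end{equation}
We have $\Pm_\Sigma=\Pic X=H^2(X;\Z)$. The image $D_i$ of the basis vector $e_i$ is the class of the $i$-th invariant prime divisor. Different indices may give equal classes. The space dual to $\Pm_\Sigma\otimes\R$ is the space of relations
\[
\Rm_\Sigma=\Big\{\lambda\in\R^m:\sum\lambda_iv_i=0\Big\},\qquad \langle D_i,\lambda\rangle=\lambda_i .
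\]

The ring $H^*(X;\Z)$ is torsion free. It is the quotient of $\Sym\Pm_\Sigma$ by the products $\prod_{i\in I}D_i$, where $\{v_i\}_{i\in I}$ does not span a cone of $\Sigma$. We call a pair $\{i,j\}$ a \emph{missing edge} if $v_i,v_j$ do not span a cone. Thus
\begin{equation}\label{eq:quadrics}
\ker\big(\Sym^2(\Pm_\Sigma\otimes\R)\to H^4(X;\R)\big)=\operatorname{span}\big\{D_iD_j:\{i,j\}\text{ is a missing edge}\big\}.
\end{equation}
The first Chern and Pontryagin classes are $c_1=\sum D_i$ and $p_1=\sum D_i^2$.

The \emph{Ehrhart polynomial} $E_\Sigma$ is the polynomial on $\Pm_\Sigma$ whose value on a convex polytope is its number of lattice points. By the Riemann--Roch theorem,
\begin{equation}\label{eq:RR}
E_\Sigma(L)=\chi(X,L)=\int_Xe^L\td(X),\qquad
\td(X)=e^{c_1/2}\hat A(X)=1+\frac{c_1}2+\frac{3c_1^2-p_1}{24}+\cdots,
\end{equation}
where $\hat A(X)$ is a universal series in the Pontryagin classes. The top homogeneous part of $E_\Sigma$ is the volume polynomial $\Vol(L)=\int_XL^n/n!$. The Pukhlikov--Khovanskii description (see~\cite{PK2} and~\cite[Section~6]{KLM}) states that
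\begin{equation}\label{eq:PK}
H^*(X;\R)\simeq\Diff(\Pm_\Sigma\otimes\R)/\Ann(\Vol).
\end{equation}
Here $\Diff$ is the algebra of differential operators with constant coefficients, and $L\in\Pm_\Sigma$ corresponds to the derivative along $L$.

For every $L\in\Pm_\Sigma$, convex or not, the number $h^0_\Sigma(L)=\dim H^0(X,L)$ is given by
\begin{equation}\label{eq:h0}
h^0_\Sigma(L)=\#\Big\{a\in\Z_{\ge0}^m:\sum a_iD_i=L\Big\}.
\end{equation}

The class $\sum a_iD_i$ is nef if and only if for each maximal cone $\sigma$ there is $u\in P(a)$ with $\langle u,v_i\rangle=-a_i$ for all $v_i\in\sigma$. The ample cone is the interior of the nef cone. Its dual is the Mori cone $\NE(X)\subset\Rm_\Sigma$.

\subsection{Monotone polytopes}
From now on $X$ is Fano, that is, $c_1$ is ample. Then $\Sigma$ is the normal fan of the \emph{monotone polytope} $\Delta=P(1,\dots,1)$. The vertex $u_\sigma\in M$ of $\Delta$ corresponding to a maximal cone $\sigma$ satisfies
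\begin{equation}\label{eq:vertex}
\langle u_\sigma,v_i\rangle=-1\ \text{ if } v_i\in\sigma,\qquad \langle u_\sigma,v_i\rangle\ge0\ \text{ if } v_i\notin\sigma.
\end{equation}
The \emph{degree} of a virtual polytope is $\deg L=\int_XLc_1^{n-1}$. It is a linear function, and $\deg D_i>0$ for all $i$.

The next two lemmas are known, see~\cite{Mu} and~\cite{Ba} respectively. We include their proofs.

\begin{lemma}\label{lem:nef}
The class $c_1-D_j$ is nef for every $j$.
\end{lemma}
\begin{proof}
The polytope of $c_1-D_j$ is $\{u\in\Delta:\langle u,v_j\rangle\ge0\}$. We check the criterion above for a maximal cone $\sigma$. If $v_j\notin\sigma$, the point $u_\sigma$ works by~\eqref{eq:vertex}.

Let $v_j\in\sigma$, and let $\tau$ be the maximal cone adjacent to $\sigma$ along the wall opposite to $v_j$. Let $w\in M$ take the value $1$ on $v_j$ and $0$ on the other generators of $\sigma$. Then $u_\tau=u_\sigma+\ell w$, where $\ell=\langle u_\tau,v_j\rangle+1\ge1$. Hence $u_\sigma+w\in\Delta$. This point takes the value $0$ on $v_j$ and $-1$ on the other generators of $\sigma$, as required.
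\end{proof}

\begin{lemma}\label{lem:edges}
Let $\{i,j\}$ be a missing edge. Then either $v_i+v_j=0$, or $v_i+v_j=v_k$ for some $k$. In the second case neither $\{i,k\}$ nor $\{j,k\}$ is a missing edge.
\end{lemma}
\begin{proof}
Choose a maximal cone $\sigma$ containing $v_i+v_j$, and write $v_i+v_j=\sum_{v_k\in\sigma}b_kv_k$ with $b_k\in\Z_{\ge0}$. At most one of $v_i,v_j$ lies in $\sigma$, so pairing with $u_\sigma$ gives $-\sum b_k\ge-1$. This proves the first claim.

Let $v_i+v_j=v_k$; clearly $k\ne i,j$. By~\eqref{eq:vertex}, every maximal cone containing $v_k$ contains $v_i$ or $v_j$. Take such a cone, containing $v_j$ say. The maximal cone adjacent to it along the wall opposite to $v_j$ contains $v_k$ but not $v_j$. Therefore it contains $v_i$.
\end{proof}

\section{The quadratic form of a Fano fan}

In this section we study the positive definite quadratic form
\[
q_\Sigma(\lambda)=\sum_{i=1}^m\langle D_i,\lambda\rangle^2=\sum_{i=1}^m\lambda_i^2
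\]
on $\Rm_\Sigma$. Quadratic forms on $\Rm_\Sigma$ are the elements of $\Sym^2(\Pm_\Sigma\otimes\R)$, and $q_\Sigma$ is a lift of $p_1$ to this space. We compare it with the lifts which could come from other torus actions.

\begin{definition}\label{def:adm}
A finite family $L_1,\dots,L_s\in\Pm_\Sigma$ is \emph{admissible} if
\begin{itemize}
\item[(a)] $\sum L_t=c_1$;
\item[(b)] $\sum L_t^2=p_1$ in $H^4(X;\R)$;
\item[(c)] for each non-zero $\lambda\in\Rm_\Sigma$, at least two of the numbers $\langle L_t,\lambda\rangle$ are non-zero.
\end{itemize}
\end{definition}

The family $D_1,\dots,D_m$ is admissible. Indeed, a non-trivial linear relation between non-zero vectors has at least two non-zero coefficients.

\begin{theorem}\label{thm:min}
Let $X$ be a toric Fano manifold and let $L_1,\dots,L_s$ be an admissible family. Then
\[
\sum_{t=1}^s(\deg L_t)^2\ \ge\ \sum_{i=1}^m(\deg D_i)^2 .
\]
If equality holds, then $\sum_t\langle L_t,\lambda\rangle^2=q_\Sigma(\lambda)$ for all $\lambda\in\Rm_\Sigma$.
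\end{theorem}
\begin{proof}
Put $q(\lambda)=\sum_t\langle L_t,\lambda\rangle^2$. By (b) and~\eqref{eq:quadrics} there are real numbers $a_{ij}$ such that
\begin{equation}\label{eq:diff}
q(\lambda)-q_\Sigma(\lambda)=\sum_{\{i,j\}\text{ missing}}a_{ij}\lambda_i\lambda_j\qquad\text{for all }\lambda\in\Rm_\Sigma.
\end{equation}
We claim that all $a_{ij}$ are non-negative.

Fix a missing edge $\{i,j\}$. Lemma~\ref{lem:edges} gives a relation $\lambda\in\Rm_\Sigma$ of the form $e_i+e_j$ or $e_i+e_j-e_k$. By the same lemma, $\{i,j\}$ is the only missing edge in the support of $\lambda$. Hence
\[
a_{ij}=q(\lambda)-q_\Sigma(\lambda).
\]
The numbers $x_t=\langle L_t,\lambda\rangle$ are integers, and by (c) at least two of them are non-zero. If $\lambda=e_i+e_j$, this gives $q(\lambda)\ge2=q_\Sigma(\lambda)$. If $\lambda=e_i+e_j-e_k$, then $\sum x_t=\langle c_1,\lambda\rangle=1$ by (a). So $\sum x_t^2$ is odd, and $q(\lambda)\ge3=q_\Sigma(\lambda)$. The claim is proved.

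The linear function $\deg$ is the element $\gamma=(\deg D_1,\dots,\deg D_m)$ of $\Rm_\Sigma$. Substituting $\gamma$ into~\eqref{eq:diff}, we get
\[
\sum_t(\deg L_t)^2-\sum_i(\deg D_i)^2=\sum_{\{i,j\}\text{ missing}}a_{ij}\deg D_i\deg D_j .
\]
All the degrees on the right are positive. So the right-hand side is non-negative, and it vanishes only if all $a_{ij}$ vanish. In that case $q=q_\Sigma$.
\end{proof}

\section{Short virtual polytopes}

In this section we find a set of virtual polytopes, defined by $q_\Sigma$ alone, on which the Ehrhart polynomial is given by the count~\eqref{eq:h0}.

\begin{definition}
A virtual polytope $L\in\Pm_\Sigma$ is \emph{short} if $\langle L,\lambda\rangle^2<q_\Sigma(\lambda)$ for all non-zero $\lambda\in\Rm_\Sigma$.
\end{definition}

Each $D_i$ is short, because the family $D_1,\dots,D_m$ satisfies condition (c) of Definition~\ref{def:adm}.

Consider the zonotope $Z=\{\sum t_iD_i:0\le t_i\le1\}\subset\Pm_\Sigma\otimes\R$. Its support function is
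\[
\eta(\lambda)=\max_{z\in Z}\langle z,\lambda\rangle=\sum_{i=1}^m\max(\lambda_i,0).
\]
Zonotopes of this kind are a familiar tool for finding acyclic line bundles on toric varieties, see for instance~\cite{BH}. The Fano condition lets us compare $Z$ with the unit ball.

\begin{lemma}\label{lem:ball}
For all $\lambda\in\NE(X)$ we have $q_\Sigma(\lambda)\le\eta(\lambda)^2$.
\end{lemma}
\begin{proof}
Write $\eta=\eta(\lambda)$ and $d=\langle c_1,\lambda\rangle=\sum\lambda_i$. Then $0\le d\le\eta$. By Lemma~\ref{lem:nef}, $\lambda_i\le d$ for all $i$. So the squares of the positive coordinates of $\lambda$ add up to at most $d\eta$. The absolute values of the negative coordinates add up to $\eta-d$, so their squares add up to at most $(\eta-d)^2$. Therefore
\[
q_\Sigma(\lambda)\le d\eta+(\eta-d)^2=\eta^2-d(\eta-d)\le\eta^2.\qedhere
\]
\end{proof}

We use the Kawamata--Viehweg vanishing theorem in the following form~\cite[Section~9.1]{La}. Let $L$ be a line bundle on a smooth complex projective variety $X$. Let $B$ be a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1)$. If $L-K_X-B$ is ample, then $H^k(X,L)=0$ for all $k>0$.

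\begin{theorem}\label{thm:short}
Let $X$ be a toric Fano manifold and let $L\in\Pm_\Sigma$ be short. Then $H^k(X,L)=0$ for all $k>0$. In particular, $E_\Sigma(L)=h^0_\Sigma(L)$.
\end{theorem}
\begin{proof}
First we show that $L+Z$ meets the ample cone. Suppose it does not. The ample cone is an open convex cone, so by separation there is a non-zero $\lambda\in\Rm_\Sigma$ which is non-negative on the ample cone and non-positive on $L+Z$. This means that $\lambda\in\NE(X)$ and $\langle L,\lambda\rangle\le-\eta(\lambda)$. By Lemma~\ref{lem:ball},
\[
\langle L,\lambda\rangle^2\ge\eta(\lambda)^2\ge q_\Sigma(\lambda),
\]
which is impossible because $L$ is short.

Since the ample cone is open, there are rational numbers $t_i\in(0,1)$ such that $L+\sum t_iD_i$ is ample. Let $B=\sum(1-t_i)D_i$, viewed as a divisor supported on the invariant prime divisors. These have simple normal crossings, and $K_X=-\sum D_i$. Thus $L-K_X-B=L+\sum t_iD_i$ is ample, and the vanishing theorem applies.
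\end{proof}

\section{Reconstruction of a monotone polytope}

In this section $X$ and $X'$ are toric Fano manifolds, and the objects related to $X'$ are marked with a prime. We fix a group isomorphism $\varphi\colon\Pm_\Sigma\to\Pm_{\Sigma'}$ such that
\begin{equation}\label{eq:hyp}
E_{\Sigma'}(\varphi(L))=E_\Sigma(L)\qquad\text{for all }L\in\Pm_\Sigma .
\end{equation}
We show in three steps that $\varphi$ comes from an isomorphism of the monotone polytopes:
\begin{itemize}
\item[(i)] $\varphi$ preserves the cohomology ring, the classes $c_1$ and $p_1$, and the degree;
\item[(ii)] $\varphi$ preserves the quadratic form;
\item[(iii)] $\varphi$ preserves the classes of invariant prime divisors, with their multiplicities.
\end{itemize}

\begin{lemma}\label{lem:ring}
The map $\varphi$ extends to an isomorphism of graded rings $H^*(X;\R)\to H^*(X';\R)$ which commutes with integration and preserves $c_1$ and $p_1$. In particular, it preserves the degree.
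\end{lemma}
\begin{proof}
Comparing the top homogeneous parts in~\eqref{eq:hyp}, we see that $X$ and $X'$ have the same dimension $n$ and that $\varphi$ preserves the volume polynomial. By~\eqref{eq:PK} it extends to a ring isomorphism. The extension commutes with integration, since it does so on the classes $L^n$.

Now~\eqref{eq:RR} and~\eqref{eq:hyp} give
\[
\int_{X'}e^{L}\big(\varphi(\td X)-\td X'\big)=0\qquad\text{for all }L\in\Pm_{\Sigma'}.
\]
The classes $e^L$ span $H^*(X';\R)$, because this ring is generated in degree two. By Poincar\'e duality, $\varphi(\td X)=\td X'$. The components of degrees $2$ and $4$ in~\eqref{eq:RR} show that $c_1$ and $p_1$ are preserved.
\end{proof}

We use $\varphi$ to identify $\Pm_\Sigma$ with $\Pm_{\Sigma'}$, and we denote this group by $\Pm$. The dual spaces $\Rm_\Sigma$ and $\Rm_{\Sigma'}$ are identified accordingly. We do not assume that the two ample cones coincide.

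\begin{lemma}\label{lem:q}
We have $q_\Sigma=q_{\Sigma'}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ring}, the family $D'_1,\dots,D'_{m'}$ is admissible for $X$, the family $D_1,\dots,D_m$ is admissible for $X'$, and the two degree functions agree. Applying Theorem~\ref{thm:min} to $X$ and then to $X'$, we get
\[
\sum_j(\deg D'_j)^2\ge\sum_i(\deg D_i)^2\ge\sum_j(\deg D'_j)^2 .
\]
The lemma follows from the equality case of that theorem.
\end{proof}

\begin{theorem}\label{thm:torelli}
Suppose that $\varphi$ satisfies~\eqref{eq:hyp}. Then $m=m'$, and after renumbering the rays of $\Sigma'$ we have $\varphi(D_i)=D'_i$ for all $i$. Moreover, there is a lattice isomorphism $g\colon M\to M'$ such that
\[
\langle g(u),v'_i\rangle=\langle u,v_i\rangle\qquad\text{for all }u\in M\text{ and all }i.
\]
In particular, $g(\Delta)=\Delta'$.
\end{theorem}
\begin{proof}
For $L\in\Pm$ put
\[
\mu(L)=\#\{i:D_i=L\},\qquad\mu'(L)=\#\{j:D'_j=L\}.
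\]
Both functions have finite support. Suppose that they differ, and choose $L$ of the smallest degree with $\mu(L)\ne\mu'(L)$.

The class $L$ is one of the $D_i$ or one of the $D'_j$, so it is short for one of the two fans. By Lemma~\ref{lem:q} it is short for both. Theorem~\ref{thm:short} and~\eqref{eq:hyp} give
\begin{equation}\label{eq:equal}
h^0_\Sigma(L)=E_\Sigma(L)=E_{\Sigma'}(L)=h^0_{\Sigma'}(L).
\end{equation}

We now compute both ends of~\eqref{eq:equal} by~\eqref{eq:h0}. Since $L\neq0$, any decomposition $L=\sum a_iD_i$ with $a_i\in\Z_{\ge0}$ has $\sum a_i\ge1$. There are $\mu(L)$ decompositions with $\sum a_i=1$. A decomposition with $\sum a_i\ge2$ involves only classes $D_i$ with $\deg D_i<\deg L$, because all the $D_i$ have positive degree. The same holds for $\Sigma'$.

By the choice of $L$, the members of degree less than $\deg L$ in the families $(D_i)$ and $(D'_j)$ are the same, with the same multiplicities. So the two fans give equally many decompositions with at least two summands. Therefore
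\[
h^0_\Sigma(L)-h^0_{\Sigma'}(L)=\mu(L)-\mu'(L)\ne0,
\]
which contradicts~\eqref{eq:equal}. Hence $\mu=\mu'$, and the first claim follows.

After the renumbering, the maps $\Z^m\to\Pm$ in the sequences~\eqref{eq:seq} for $\Sigma$ and $\Sigma'$ coincide. So $M$ and $M'$ have the same image in $\Z^m$, and this defines $g$. Finally, $\Delta$ and $\Delta'$ are given by the inequalities $\langle\,\cdot\,,v_i\rangle\ge-1$ and $\langle\,\cdot\,,v'_i\rangle\ge-1$, so $g(\Delta)=\Delta'$.
\end{proof}

\section{Rigidity of toric Fano manifolds}

In this section we prove the results stated in the Introduction.

\subsection{Topological rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (i)$\Rightarrow$(ii) is clear.

(ii)$\Rightarrow$(iii). By Novikov's theorem~\cite{No}, a homeomorphism between closed smooth manifolds preserves the rational Pontryagin classes. The cohomology of a toric manifold is torsion free, so the integral classes are preserved too.

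(iii)$\Rightarrow$(iv). The ring isomorphism maps $H^{2n}(X;\Z)\simeq\Z$ onto $H^{2n}(X';\Z)\simeq\Z$, so it commutes with integration up to sign. The sign is positive, since $c_1^n$ has positive integral on both manifolds. The class $\td=e^{c_1/2}\hat A$ is preserved. Hence, by~\eqref{eq:RR}, so is the Ehrhart polynomial.

(iv)$\Rightarrow$(i). Let $g$ be the isomorphism from Theorem~\ref{thm:torelli}. Its dual $N'\to N$ sends $v'_i$ to $v_i$, and it maps the normal fan $\Sigma'$ of $\Delta'$ onto the normal fan $\Sigma$ of $\Delta$. The resulting toric isomorphism $X'\to X$ pulls $D_i$ back to $D'_i$. Therefore it induces $\varphi$.
\end{proof}

Toric Fano manifolds have no non-trivial small deformations~\cite{BB}. We obtain a global statement, in which the other fibres need not be Fano, or even K\"ahler.

\begin{corollary}
If two toric Fano manifolds are fibres of a proper holomorphic submersion over a connected complex manifold, then they are isomorphic.
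\end{corollary}
\begin{proof}
A smooth trivialization of the family along a path gives a diffeomorphism between the fibres. It preserves $c_1$, which is the restriction of the first Chern class of the vertical tangent bundle.
\end{proof}

\begin{remark}\label{rem:sharp}
The Fano condition cannot be weakened to $c_1$ being nef and big, even for one of the two manifolds. The surfaces $F_0$ and $F_2$ are deformation equivalent but not isomorphic.

The condition on $c_1$ cannot be dropped either. The toric Fano threefolds $\mathbb P(\Om\oplus\Om(1,1))$ and $\mathbb P(\Om\oplus\Om(1,-1))$ over $\C P^1\times\C P^1$ are diffeomorphic, by complex conjugation on the second factor of the base. They have $c_1^3=52$ and $c_1^3=44$ respectively.
\end{remark}

\begin{remark}\label{rem:open}
In the language of virtual polytopes, the stronger conjecture of~\cite{CLMP1} says that the lattice $\Pm_\Sigma$, the volume polynomial and the class of $\Delta$ already determine $\Delta$. By Theorem~\ref{thm:main}, it is equivalent to the following statement: if the cohomology rings of two toric Fano manifolds admit an isomorphism preserving $c_1$, then they admit one preserving both $c_1$ and the Pontryagin classes. We leave this open. For Bott manifolds every ring isomorphism preserves the Pontryagin classes~\cite{CMM}, so we recover the main theorem of~\cite{CLMP1}.
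\end{remark}

\subsection{Uniqueness of toric structures}

A \emph{toric action} on a closed connected symplectic manifold $(Y,\omega)$ of dimension $2n$ is an effective Hamiltonian action of an $n$-dimensional torus. We use Delzant's theorem~\cite{De} in the following form.
\begin{itemize}
\item The moment polytope is $P(a)$ for some $a\in\R^m$, and its normal fan $\Sigma$ is smooth. The manifold $Y$ is equivariantly diffeomorphic to the toric variety of $\Sigma$ in such a way that $\omega$ becomes a K\"ahler form. With a suitable normalization, its class is $\sum a_iD_i$.
\item An isomorphism of lattices which matches two moment polytopes up to translation is covered by a symplectomorphism. This symplectomorphism is equivariant with respect to the corresponding isomorphism of tori.
\end{itemize}
We call a toric action \emph{Fano} if its toric variety is Fano.

\begin{theorem}\label{thm:symp}
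Let $(Y,\omega)$ and $(Y',\omega')$ carry Fano toric actions of tori $T$ and $T'$. Let $f\colon Y'\to Y$ be a homeomorphism with $f^*[\omega]=[\omega']$ and $f^*c_1(Y)=c_1(Y')$, for example a symplectomorphism. Then there is a symplectomorphism $F\colon Y'\to Y$ which is equivariant with respect to an isomorphism $T'\to T$ and satisfies $F^*=f^*$ in cohomology.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}, $f^*$ preserves the Ehrhart polynomial. So Theorem~\ref{thm:torelli} applies: we may assume that $f^*D_i=D'_i$, and we have the isomorphism $g\colon M\to M'$. Let $P(a)$ and $P'(a')$ be the moment polytopes. The equality $f^*[\omega]=[\omega']$ reads $\sum(a_i-a'_i)D'_i=0$. By~\eqref{eq:seq}, the polytope $g(P(a))=P'(a)$ is then a translate of $P'(a')$.

Delzant's theorem gives an equivariant symplectomorphism $F$. It maps the preimage of the $i$-th facet to the preimage of the $i$-th facet and respects the symplectic orientations. Hence $F^*D_i=D'_i$ for all $i$, and $F^*=f^*$.
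\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mcduff}]
Let $(Y,\omega)$ be monotone, that is, let $c_1(Y)$ be a positive multiple of $[\omega]$. For any toric action on $Y$, the class $[\omega]$ is a K\"ahler class on the corresponding toric variety. So $c_1$ is ample and the action is Fano. Given two toric actions on $Y$, apply Theorem~\ref{thm:symp} with $f=\mathrm{id}_Y$.
\end{proof}

\end{document}
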